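\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\def\Rm{\mathrm{Rm}}
\def\Ric{\mathrm{Ric}}
\def\sect{\mathrm{sec}}
\def\Vol{\mathrm{Vol}}
\def\inj{\mathrm{inj}}

\begin{document}

\title[Uniqueness under one-sided curvature bounds]{Uniqueness of Ricci flow under one-sided curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two complete Ricci flows with the same initial metric coincide if the sectional curvature of one is at most $C/t$ and the sectional curvature of the other is bounded below. No non-collapsing is assumed, and the second flow is not required to have any upper curvature bound. In particular, Shi's solution is unique among all complete solutions with sectional curvature bounded below. The proof rests on a pseudolocality theorem for arbitrarily collapsed regions, in which the radius of the region is measured at the final time.
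\end{abstract}

\maketitle

\section{Introduction}

Let $g_0$ be a complete metric on a connected manifold $M^n$, $n\geq2$. We study solutions of Hamilton's Ricci flow \cite{Ham82}
$$\partial_t g=-2\Ric(g(t)),\qquad g(0)=g_0,$$
which are smooth on $M\times[0,T]$. A solution is \emph{complete} if every $g(t)$ is complete. When $g_0$ has bounded curvature, Shi \cite{Shi} constructed a complete solution of bounded curvature, and Chen--Zhu \cite{CZ} showed that there is only one such solution. One would like to know how much of the assumption on the solution is really needed for uniqueness.

On surfaces no curvature assumption is needed, by the work of Chen \cite{Chen}, Giesen--Topping \cite{GT} and Topping \cite{Top15}. In higher dimensions there are two lines of results.

The first keeps a two-sided curvature bound on both solutions, but lets it degenerate as $t\to0$. This is motivated by the many constructions of flows with $|\Rm|\leq C/t$, for example \cite{CRW,Hoc,BCW,ST}. Kotschwar \cite{K1,K2} introduced an energy method which handles bounds integrable in time. Lee \cite{Lee17} treated $|\Rm|\leq\epsilon/t$ when the initial curvature grows polynomially, and Lee--Ma \cite{LM} treated $|\Rm|\leq C/t$ for flows uniformly equivalent to $g_0$. Lee \cite{Lee25} then settled the whole class $|\Rm|\leq C/t$. For singular initial data see Flower--Lee--Schulze \cite{FLS}, where both flows again satisfy such a bound.

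The second line removes the upper curvature bound from the solution. Chen \cite{Chen} did this for three-manifolds of bounded non-negative curvature. Sheng--Wang \cite{SW} proved uniqueness among solutions with complex sectional curvature bounded below, for non-collapsed initial metrics of bounded curvature. Following Cheng--Zhang \cite{ChZ}, Huang--Peng \cite{HP1,HP2} recently extended Perelman's pseudolocality theorem \cite{P} to all complete flows. They deduced short-time uniqueness among all complete flows when $g_0$ has Ricci curvature bounded below and positive injectivity radius. In general dimension, all of these results require $M$, or a cover of $M$, to be non-collapsed.

Collapsing is a real obstruction. Pseudolocality is false for collapsed regions: in an example of Topping (see \cite[Example 4.5]{HRW}), the caps of a thin flat cylinder travel to its middle in an arbitrarily short time. Worse, the contracting cusp \cite{Top12,TY} is a complete flow with curvature bounded below, which converges as $t\to0$ to a complete hyperbolic metric away from a single point, and whose maximal curvature is of order $t^{-2}$. A uniqueness theorem for collapsed metrics has to rule out high curvature entering from infinity in this manner.

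In this paper we do so under a lower curvature bound.

\begin{thm}\label{main}
Let $g(t)$ and $\tilde g(t)$, $t\in[0,T]$, be complete Ricci flows on $M^n$ with $g(0)=\tilde g(0)$. Suppose that for some $\alpha>0$,
$$\sect(\tilde g(t))\leq\frac{\alpha}{t}\qquad\text{and}\qquad\sect(g(t))\geq-\alpha\qquad\text{on }M\times(0,T].$$
Then $g(t)=\tilde g(t)$ for all $t\in[0,T]$.
\end{thm}

Nothing is assumed on the initial metric beyond what these two bounds imply. Theorem \ref{general} below also allows the lower bound to degenerate like $-\alpha/t$, under a mild condition on distances. In that form the result contains the Riemannian uniqueness theorems of \cite{CZ,Lee17,Lee25}. Taking $\tilde g$ to be Shi's solution gives the following, which removes the non-collapsing hypothesis from \cite{SW} and weakens its curvature condition.

\begin{cor}\label{shi}
Let $g_0$ be complete with bounded curvature. Every complete Ricci flow from $g_0$ with sectional curvature bounded below agrees with Shi's solution for as long as both exist.
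\end{cor}

The main ingredient is a pseudolocality theorem with no hypothesis on volume. We write $d_t$ and $B_t$ for distances and balls of $g(t)$.

\begin{thm}\label{local}
For each $n$ there are $\epsilon_0,C_0>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a complete Ricci flow on $M^n$, let $p\in M$ and $r>0$, and put $V=B_T(p,r)$. Suppose that $T\leq\epsilon_0r^2$ and
\begin{enumerate}
\item[(i)] $|\Rm(g(0))|\leq r^{-2}$ on $V$;
\item[(ii)] $\sect(g(t))\geq-r^{-2}$ on $V\times[0,T]$.
\end{enumerate}
Then $|\Rm|(p,T)\leq C_0r^{-2}$.
\end{thm}

Topping's capped cylinder has non-negative curvature, so the theorem is false if $B_T(p,r)$ is replaced by $B_0(p,r)$. The point is that an incoming cap brings its own points with it. The ball at the final time contains these points, and hypothesis (i) detects them. In the contracting cusp, the point in question is exactly the one missing at time zero.

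It is well known that one can try to handle collapsing by passing to a local cover; see \cite{HRW}. The difficulty is that the short loops which define the cover may become contractible in a small ball when a cap arrives. We show that this cannot happen near the region where the curvature is already controlled. That region is a superlevel set of the distance to $M\setminus V$, which is semiconcave. A retraction of Sharafutdinov type \cite{Sha} pushes a neighbourhood of parabolic size into the region, and we use the retraction to extend the cover.

We do not prove uniqueness from a collapsed metric of bounded curvature among \emph{all} complete flows. The lower curvature bound is used in an essential way, and we do not know whether it can be removed.

\section{Curvature estimate on collapsed regions}

We normalize $|\Rm|$ so that it bounds the absolute value of every sectional curvature. The length of a curve in $g(t)$ is denoted by $L_t$. In this section $C$ denotes dimensional constants. Besides comparison geometry and Shi's local derivative estimates \cite{Shi}, we use three known results.

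\smallskip
(A) (Petrunin \cite{Pet2}; for this local form see \cite[Section 2]{LP}.) Suppose a possibly incomplete $n$-manifold has $\sect\geq-1$, and $\bar B(p,2r)$ is compact for some $r<1$. Then the scalar curvature $\mathcal R$ satisfies $\int_{B(p,r)}\mathcal R\leq Cr^{n-2}$.

\smallskip
(B) (Chen \cite[Theorem 3.1]{Chen}.) Suppose that along a Ricci flow $B_t(p,r)\Subset M$ for all $t\in[0,T]$, that $|\Rm|\leq r^{-2}$ on $B_0(p,r)$ at $t=0$, and that $|\Rm|\leq\beta/t$ on $B_t(p,r)$ for some $\beta\geq1$. Then $|\Rm|(p,t)\leq e^{C\beta}r^{-2}$.

\smallskip
(C) (See \cite[Section 2]{Pet1}.) Let $u$ be a $1$-Lipschitz function which is $\lambda$-concave, meaning that $(u\circ\gamma)''\leq\lambda$ along unit speed geodesics. Then $u$ has a continuous gradient semiflow $\phi_s$ of speed at most $1$. The map $\phi_s$ is $e^{\lambda s}$-Lipschitz and fixes the maximum points of $u$. The function $u(\phi_sz)$ is non-decreasing in $s$, and for every $x$ and almost every $s$,
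\begin{equation}\label{gradflow}
\frac{d}{ds}\,\frac12d(x,\phi_sz)^2\leq u(\phi_sz)-u(x)+\frac\lambda2d(x,\phi_sz)^2.
\end{equation}
These statements only require $\lambda$-concavity on an open set containing the gradient curves and the geodesics between the points involved.

\subsection{The non-collapsed case}

We first need a version of pseudolocality for incomplete flows. The use of (A) to control the loss of volume comes from Cabezas-Rivas and Wilking \cite{CRW}.

\begin{lma}\label{noncollapsed}
There are $\delta(n)>0$ and $C_1(n)\geq1$ with the following property. Let $g(t)$, $t\in[0,T]$, be a possibly incomplete Ricci flow on $M^n$ with $T\leq\delta r^2$. Suppose that $\sect(g(t))\geq-r^{-2}$ and $B_t(p,r)\Subset M$ for all $t$. Suppose also that $|\Rm(g(0))|\leq r^{-2}$ on $B_0(p,r)$ and $\inj_{g(0)}(p)\geq r$. Then $|\Rm|(p,t)\leq C_1r^{-2}$ for all $t\in[0,T]$.
\end{lma}

\begin{proof}
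Scale so that $r=1$. Let $\sigma>0$ be small, and suppose $T\leq\sigma^{n+3}$. The fixed set $X=B_0(p,\sigma)$ has $g(0)$-volume at least $(1-C\sigma)\omega_n\sigma^n$. Since $\Ric\geq-(n-1)$, it lies in $B_t(p,(1+C\sigma)\sigma)$ for all $t$. By (A),
$$\frac d{dt}\Vol_t(X)=-\int_X\mathcal R\geq-\int_{B_t(p,1/4)}\big(\mathcal R+n(n-1)\big)\geq-C.$$
Hence $\Vol_t(X)\geq(1-C\sigma)\omega_n\sigma^n$, and the Bishop--Gromov inequality gives
\begin{equation}\label{vol}
\Vol_t(B_t(z,s))\geq(1-C\sigma)\omega_ns^n\qquad\text{for }z\in B_t(p,\sigma^2),\ 0<s\leq\sigma.
\end{equation}

Put $\mu(z,t)=\min\{\sqrt t,\ \sigma^2-d_t(p,z)\}$. We claim that if $\sigma=\sigma(n)$ is small enough, then $\mu^2|\Rm|\leq\sigma^{-1}$ on the compact set $\{\mu\geq0\}$. If not, take a sequence of counterexamples with $\sigma\to0$. In each of them choose a maximum point $(z,t_*)$ of $\mu^2|\Rm|$, and put $\mu_*=\mu(z,t_*)$ and $Q=|\Rm|(z,t_*)$. Then $\mu_*^2Q\to\infty$, and
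$$|\Rm|\leq4Q\quad\text{on }B_t(p,\sigma^2-\mu_*/2)\quad\text{for }t\in[t_*/4,t_*].$$
While a point lies in this ball, its distance to $p$ decreases at a rate of at most $C\sqrt Q$, by \cite[Theorem 17.2]{Ham95}. Running time backwards, we see that the points of $B_{t_*}(z,Q^{-1/2})$ stay in the ball for $t\in[t_*-Q^{-1},t_*]$. By Shi's estimates and \eqref{vol}, the balls $B_{t_*}(z,Q^{-1/2}/2)$ with the metrics $Qg(t_*)$ subconverge smoothly. The limit ball has $\sect\geq0$ and Euclidean volume, so it is flat. This contradicts $|\Rm|=1$ at its centre, and proves the claim.

Fix such a $\sigma\leq1/4$ and let $\delta=\sigma^{n+3}$. Then $\sqrt t\leq\sigma^2/2$, so $|\Rm|\leq\sigma^{-1}/t$ on $B_t(p,\sigma^2/2)$. Now apply (B).
\end{proof}

\subsection{The collapsed case}

\begin{proof}[Proof of Theorem \ref{local}]
Scale so that $r=1$. We use the following dimensional constants. Let $c=1/200$, let $\delta$ and $C_1$ be as in Lemma \ref{noncollapsed}, and let $\iota\in(0,1)$ be the constant in \eqref{inj} below, which does not depend on the choices that follow. Put
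$$K=\frac{2C_1}{\iota^2c^2},\qquad N=10^4K.$$
Choose $a$ so large that
\begin{equation}\label{speed}
\exp(2nKN/a)\leq\frac32,\qquad\frac{N}{c^2a}\leq\delta\iota^2,
\end{equation}
and let $\epsilon_0=1/(4(a+n))$.

By (ii), for curves in $V$ and $s\leq t$ we have
\begin{equation}\label{mono}
L_t\leq e^{(n-1)(t-s)}L_s\leq\tfrac32L_s.
\end{equation}
Define continuous functions
$$W(x,t)=\min\{d_t(x,M\setminus V),1\},\qquad\rho(x,t)=W(x,t)-\tfrac12-(a+n)t,$$
with $W\equiv1$ if $V=M$. A shortest geodesic from $x\in V$ to $M\setminus V$ lies in $V$ except for its endpoint. So \eqref{mono} gives
\begin{equation}\label{rho}
\rho(x,s)\geq\rho(x,t)+a(t-s)\qquad\text{for }s\leq t.
\end{equation}
Hessian comparison along the same geodesic shows that $\rho(\cdot,t)$ is $5$-concave on $\{W(\cdot,t)>1/4\}$, since $\coth(1/4)<5$.

We will prove that
\begin{equation}\label{claim}
\rho(x,t)\,|\Rm|(y,t)<K\quad\text{whenever }\rho(x,t)\geq0\text{ and }d_t(x,y)\leq c\sqrt{\rho(x,t)}.
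\end{equation}
As $\rho(p,T)\geq1/4$, this gives the theorem with $C_0=4K$.

The triples $(x,y,t)$ in \eqref{claim} form a compact subset of $V\times V\times[0,T]$, and \eqref{claim} holds at $t=0$ by (i). Suppose that it fails. Let $t_1>0$ be the first time at which it does, say for the points $x$ and $y$. Put
$$\rho_1=\rho(x,t_1)\in(0,\tfrac12],\qquad\ell=c\sqrt{\rho_1},\qquad t_0=\max\{0,\ t_1-N\rho_1/a\}.$$

\smallskip
\noindent\emph{Step 1: the controlled region.} We have
\begin{equation}\label{flat}
|\Rm(g(t_0))|\leq(100\ell)^{-2}\qquad\text{on }B_{t_0}(x,100\ell).
\end{equation}
If $t_0=0$, this follows from (i), because $100\ell\leq1/2\leq W(x,0)$. If $t_0>0$, then $\rho(x,t_0)\geq N\rho_1$ by \eqref{rho}, and \eqref{flat} follows from \eqref{claim} at time $t_0$.

Let
$$G=\{z:\rho(z,t_1)\geq\rho_1/2\}\cup\bar B_{t_1}(x,\ell/2).$$
We claim that
\begin{equation}\label{good}
L_{t_0}\leq\tfrac32L_{t_1}\qquad\text{for curves in }G.
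\end{equation}
By \eqref{speed}, a bound $|\Rm|\leq2K/\rho_1$ changes lengths by a factor of at most $3/2$ during any subinterval of $[t_0,t_1]$. It therefore suffices to check this bound on $G\times[t_0,t_1)$. On the first part of $G$ it follows from \eqref{rho} and \eqref{claim}. These also give $|\Rm|\leq K/\rho_1$ on $\bar B_t(x,\ell)$ for $t<t_1$. Take a curve from $x$ with $L_{t_1}\leq\ell/2$, and run time backwards. As long as its length is at most $\ell$, the curvature bound holds along it, and then its length is at most $3\ell/4$. By continuity this remains true down to $t_0$. This covers the second part of $G$.

\smallskip
\noindent\emph{Step 2: a retraction into $G$.} In this step all distances refer to $g(t_1)$. The function $u=\min\{\rho(\cdot,t_1),\rho_1\}$ is $1$-Lipschitz and $5$-concave on $B_{t_1}(x,1/4)$, and $x$ is a maximum point. Let $\phi_s$ be its gradient semiflow, restricted to
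$$B=B_{t_1}(x,10\ell)\subset V\qquad\text{and}\qquad0\leq s\leq\tfrac1{10}.$$
By (C), each $\phi_s$ fixes $x$, is $2$-Lipschitz, and takes values in $B_{t_1}(x,20\ell)$. Since $40\ell<1/4$, all curves involved stay where $u$ is $5$-concave. Put $\Psi=\phi_{1/10}$.

We claim that $\Psi(B)\subset G$. Otherwise there is $z\in B$ with $u(\phi_sz)<\rho_1/2$ for all $s\leq1/10$. Then \eqref{gradflow} gives
$$\frac d{ds}\,\frac12d(x,\phi_sz)^2\leq-\frac{\rho_1}2+1000\ell^2\leq-\frac{\rho_1}4.$$
So $\frac12d(x,\Psi z)^2\leq50\ell^2-\rho_1/40<0$, which is absurd. By \eqref{good}, we conclude that
\begin{equation}\label{psi}
L_{t_0}(\Psi\circ\gamma)\leq3L_{t_1}(\gamma)\qquad\text{for every curve }\gamma\text{ in }B.
\end{equation}

\smallskip
\noindent\emph{Step 3: unwrapping $B$.} Let $D\subset T_xM$ be the open ball of $g(t_0)$-radius $100\ell$, and let $\exp:D\to M$ be the exponential map of $g(t_0)$. By \eqref{flat} it is a local diffeomorphism. By the Gauss lemma, a curve from $x$ with $L_{t_0}<100\ell$ has a unique lift to $D$ starting at $0$, and $|v|\leq L_{t_0}$ along the lift.

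Let $\hat B$ be the component of
$$\{(z,v)\in B\times D:\ \exp(v)=\Psi(z)\}$$
containing $\hat x=(x,0)$. The projection $\hat B\to B$ is a local homeomorphism. We use it to pull back the smooth structure and the Ricci flow $g(t)$, $t\in[t_0,t_1]$. Denote the resulting balls by $\hat B_t$.

By \eqref{psi}, every curve from $x$ with $L_{t_1}<10\ell$ lifts to a curve in $\hat B$ from $\hat x$. Also $\hat B_{t_1}(\hat x,9\ell)$ lies in the compact subset of $\hat B$ where $d_{t_1}(x,z)\leq9\ell$ and $|v|\leq27\ell$. Together with \eqref{mono}, this shows that
\begin{equation}\label{compact}
\hat B_t(\hat x,6\ell)\Subset\hat B\qquad\text{for all }t\in[t_0,t_1].
\end{equation}

Next we show that at time $t_0$ there is no non-constant geodesic loop at $\hat x$ of length at most $\ell/8$. Suppose there were one, and write it as $(\gamma,v)$. The loops $\phi_s\circ\gamma$ are based at $x$. By \eqref{mono} they have $L_{t_1}\leq3\ell/8$, so they lie in $G$. By \eqref{good} they have $L_{t_0}<\ell$. They therefore lift to a continuous family of curves in $D$ starting at $0$. The endpoints of these lifts lie in the discrete set $\exp^{-1}(x)$, so they do not depend on $s$. For $s=1/10$ the lift is the closed curve $v$. For $s=0$ it is a non-trivial radial segment, because $\gamma$ is a geodesic of $g(t_0)$. This is a contradiction.

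By \eqref{flat}, the curvature of $\hat B_{t_0}(\hat x,6\ell)$ at time $t_0$ is at most $(100\ell)^{-2}$. Hence the injectivity radius at $\hat x$ is at least $\ell/16$. Volume comparison and the local estimate of Cheeger--Gromov--Taylor \cite[Theorem 4.3]{CGT} now give a constant $\iota=\iota(n)\in(0,1)$ such that
\begin{equation}\label{inj}
\inj_{g(t_0)}(w)\geq\iota\ell\qquad\text{for all }w\in\hat B_{t_0}(\hat x,2\ell).
\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.} Let $w\in\hat B_{t_0}(\hat x,2\ell)$. By \eqref{mono} and \eqref{compact}, we have $\hat B_t(w,\iota\ell)\Subset\hat B$ for all $t\in[t_0,t_1]$. On $\hat B$ we have $\sect\geq-1$, and $t_1-t_0\leq\delta(\iota\ell)^2$ by \eqref{speed}. So Lemma \ref{noncollapsed} applies at $w$ with radius $\iota\ell$, and gives
$$|\Rm|\leq\frac{C_1}{\iota^2\ell^2}=\frac{K}{2\rho_1}\qquad\text{on }\hat B_{t_0}(\hat x,2\ell)\times[t_0,t_1].$$
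Lengths in this set therefore change by a factor of at most $3/2$. In particular the set contains $\hat B_{t_1}(\hat x,4\ell/3)$. Since $d_{t_1}(x,y)\leq\ell$, the point $y$ has a lift in the latter ball. Thus $\rho_1|\Rm|(y,t_1)\leq K/2$, contrary to the choice of $y$. This proves \eqref{claim}.
\end{proof}

Theorem \ref{local} has the following immediate global form. If a complete flow has $|\Rm(g(0))|\leq k$ and $\sect(g(t))\geq-k$, then $|\Rm|\leq C_0k$ for $t\leq\epsilon_0/k$.

\section{Uniqueness of Ricci flow}

We now prove a more precise version of Theorem \ref{main}.

\begin{thm}\label{general}
Let $g(t)$ and $\tilde g(t)$, $t\in[0,T]$, be complete Ricci flows on $M^n$ with $g(0)=\tilde g(0)$. Suppose that there are $\alpha\geq1$, $\gamma\in(0,1]$ and a proper continuous function $f:M\to[0,\infty)$ such that for all $t\in(0,T]$,
\begin{enumerate}
\item[(i)] $\sect(\tilde g(t))\leq\alpha/t$;
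\item[(ii)] $\sect(g(t))\geq-\alpha/t$;
\item[(iii)] $|f(x)-f(y)|\leq t^\gamma$ whenever $d_{g(t)}(x,y)\leq\sqrt t$.
\end{enumerate}
Then $g(t)=\tilde g(t)$ for all $t\in[0,T]$.
\end{thm}

Condition (iii) holds in each of the following cases, with $f$ a small multiple of the distance from a fixed point.
\begin{enumerate}
\item[(a)] $g(t)\geq t^{2\theta}\bar g$ for some complete metric $\bar g$ and some $\theta\in[0,1/2)$. Use the distance of $\bar g$, and $\gamma=1/2-\theta$.
\item[(b)] $\Ric(g(t))\geq-k-\theta/t$ for some $k\geq0$ and $\theta\in[0,1/2)$. This implies (a), with $\bar g$ a multiple of $g(T)$.
\item[(c)] $\Ric(g(t))\leq k/t$ for some $k$. Then $d_{g(0)}\leq d_{g(t)}+C\sqrt t$ by \cite[Theorem 17.2]{Ham95}. Use the distance of $g(0)$, and $\gamma=1/2$.
\end{enumerate}
By (b), Theorem \ref{general} implies Theorem \ref{main} and Corollary \ref{shi}. By (c), it contains the theorem of \cite{Lee25}, which our proof does not use.

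The proof alternates between extending weak estimates in time and improving them, on a slowly shrinking domain. This scheme is due to Hochard \cite{Hoc} and Simon--Topping \cite{ST}, and was applied to uniqueness in \cite{Lee25} through the harmonic map heat flow. Here the extension comes from Theorem \ref{local}. The improvement comes from Kotschwar's energy, localized in the spirit of the maximum principle of Lee--Tam \cite{LT}.

A complete flow has scalar curvature at least $-n/(2t)$, by \cite[Corollary 2.3]{Chen}. So after enlarging $\alpha$, condition (i) gives $|\Rm(\tilde g(t))|\leq\alpha/t$. Shi's estimates then give
\begin{equation}\label{tilde}
|\tilde\nabla^j\Rm(\tilde g(t))|\leq C(n,\alpha,j)\,t^{-1-j/2}.
\end{equation}
We write $\tilde B_t$ for balls of $\tilde g(t)$, and $\Omega_R=\{f<R\}\Subset M$.

\subsection{The energy quantities}

As in \cite{K1}, let
$$h=g-\tilde g,\qquad A=\Gamma-\tilde\Gamma,\qquad S=\Rm(g)-\Rm(\tilde g),$$
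where the curvatures are regarded as $(3,1)$-tensors. Put
$$P=|h|_{\tilde g}+\sqrt t\,|A|_{\tilde g}+t|S|_{\tilde g}.$$
The two flows are smooth up to $t=0$ and have the same initial metric, so all their time derivatives agree at $t=0$. Hence $P=O(t^j)$ for every $j$, uniformly on compact sets.

Consider a region on which
\begin{equation}\label{weak}
P\leq\Lambda\qquad\text{and}\qquad g\geq\Lambda^{-1}\tilde g.
\end{equation}
There the two metrics are uniformly equivalent and $|\Rm(g)|\leq C/t$, where $C=C(n,\alpha,\Lambda)$. By \eqref{tilde}, the evolution equations of \cite[Section 1.1]{K1} give
\begin{align*}
|\partial_th|&\leq C|S|,\\
|\partial_tA|&\leq C\big(|\nabla S|+t^{-1}|A|+t^{-3/2}|h|\big),\\
|\partial_tS-\Delta S-\operatorname{div}U|&\leq C\big(t^{-1}|S|+t^{-3/2}|A|+t^{-2}|h|\big),
\end{align*}
for a tensor $U$ with $|U|\leq C(t^{-1}|A|+t^{-3/2}|h|)$. Here norms and derivatives are those of $g(t)$.

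Let $\mathcal E=|h|^2+t|A|^2+t^2|S|^2$, which is comparable to $P^2$. Let $\psi$ be a time-independent Lipschitz function with compact support in the region. Integration by parts gives
$$2\int\psi^2\langle\Delta S+\operatorname{div}U,S\rangle\leq\int\Big(-\psi^2|\nabla S|^2+C\psi^2|U|^2+C|\nabla\psi|^2|S|^2\Big).$$
Moreover $t\,\partial_t|A|^2\leq t^2|\nabla S|^2+C\mathcal E/t$, so the terms in $\nabla S$ cancel in the derivative of the energy. We obtain
\begin{equation}\label{energy}
\frac d{dt}\int\psi^2\mathcal E\,d\mu_{g(t)}\leq C\int\Big(\frac{\psi^2}t+|\nabla\psi|^2\Big)\mathcal E\,d\mu_{g(t)}.
\end{equation}

\subsection{Extending the estimates in time}

\begin{lma}\label{extend}
There are $\epsilon\in(0,1)$ and $\Lambda\geq2$, depending only on $n$ and $\alpha$, with the following property. Suppose $P\leq1/2$ on $\Omega_R\times(0,\tau]$, and let $\tau'=\min\{(1+\epsilon)\tau,T\}$. Then \eqref{weak} holds on $\Omega_{R-4\tau^\gamma}\times(0,\tau']$.
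\end{lma}

\begin{proof}
On $\Omega_R\times(0,\tau]$ we have $\frac12\tilde g\leq g\leq\frac32\tilde g$ and $|\Rm(g)|\leq\alpha'/t$, for some $\alpha'(n,\alpha)\geq\alpha$. Let $r^2=\tau/\alpha'$ and $\epsilon=\epsilon_0/\alpha'$. Then $\sect(g(t))\geq-r^{-2}$ for $t\geq\tau$.

Let $x\in\Omega_{R-2\tau^\gamma}$ and $t\in[\tau,\tau']$. By (iii), $B_{g(t)}(x,r)\subset\Omega_R$. We can therefore apply Theorem \ref{local} to $g$ on the interval $[\tau,t]$, and get $|\Rm(g)|(x,t)\leq C_0\alpha'/\tau$. Thus $|\Rm(g)|\leq C/t$ on $\Omega_{R-2\tau^\gamma}\times(0,\tau']$.

If $x\in\Omega_{R-4\tau^\gamma}$, then $B_{g(\tau/2)}(x,\sqrt{\tau/2})\subset\Omega_{R-2\tau^\gamma}$ by (iii). Shi's estimate gives $|\nabla\Rm(g)|(x,t)\leq C\tau^{-3/2}$ for $t\in[\tau,\tau']$. Now integrate $\partial_tg=-2\Ric$ and $\partial_t\Gamma=g^{-1}*\nabla\Ric$ over $[\tau,t]$, together with the same equations for $\tilde g$. This gives \eqref{weak}.
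\end{proof}

\subsection{Energy argument}

\begin{lma}\label{improve}
For each $\Lambda$ there is $C_2=C_2(n,\alpha,\gamma,\Lambda)$ such that, if \eqref{weak} holds on $\Omega_R\times(0,\tau]$, then
$$P(x,t)\leq\frac{C_2\,t^\gamma}{R-f(x)}\qquad\text{on }\Omega_R\times(0,\tau].$$
\end{lma}

\begin{proof}
Constants in this proof depend only on $n,\alpha,\gamma,\Lambda$, unless indicated otherwise. Put
$$\xi(x,t)=\frac{R-f(x)}{t^\gamma},\qquad E(x,t)=\frac1{\Vol(\tilde B_t(x,\sqrt t))}\int_{\tilde B_t(x,\sqrt t)}P(\cdot,t)^2,$$
where volumes refer to $\tilde g(t)$. The two metrics are equivalent on $\Omega_R$. Subdividing curves and using (iii), we find a constant $b$ such that for every $L\geq1$,
\begin{equation}\label{balls}
\xi(x,t)>bL\quad\Longrightarrow\quad|f-f(x)|\leq bLt^\gamma\ \text{ on }\tilde B_t(x,L\sqrt t).
\end{equation}
In particular, the closure of this ball then lies in $\Omega_R$.

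\smallskip
\noindent\emph{Step 1: one doubling of time.} We claim that for $L\geq2$ and $\xi(x,t)>bL$,
\begin{equation}\label{onestep}
E(x,t)\leq C_3\Big(\sup_{y\in\tilde B_t(x,L\sqrt t)}E(y,t/2)+e^{-L}\Big),
\end{equation}
where $C_3$ does not depend on $L$.

The metrics $\tilde g(s)$, $s\in[t/2,t]$, are uniformly equivalent on $M$. Let $v=\Vol(\tilde B_t(x,\sqrt t))$. By volume comparison there is $\nu(n,\alpha)\geq1$ such that $\Vol(\tilde B_t(x,j\sqrt t))\leq Ce^{\nu j}v$ for all $j\geq1$. Put
$$w=\exp\big(-\nu\,d_{\tilde g(t)}(x,\cdot)/\sqrt t\big),\qquad\psi=(w-e^{-\nu L})_+.$$
Then $\int_Mw^2\leq Cv$. On the support of $\psi$ we have $|\nabla\psi|^2\leq Ct^{-1}(\psi^2+e^{-2\nu L})$ and $\mathcal E\leq C$. Integrating \eqref{energy} over $[t/2,t]$ gives
$$\int\psi^2P(\cdot,t)^2\leq C\int\psi^2P(\cdot,t/2)^2+Ce^{-L}v.$$
The left side is at least $C^{-1}vE(x,t)$. To estimate the right side, cover $\tilde B_t(x,L\sqrt t)$ by balls $\tilde B_{t/2}(y_i,\sqrt{t/2})$ with centres in it and with bounded overlap. On each of them $w$ varies by a bounded factor. So the integral on the right is at most $C\sup_iE(y_i,t/2)\int_Mw^2$. This proves \eqref{onestep}.

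\smallskip
\noindent\emph{Step 2: decay of the energy.} Let $N\geq2$ be so large that $4C_32^{-\gamma N}\leq1/2$. Define
$$m=\sup\{\xi(x,t)^NE(x,t):\ 0<t\leq\tau,\ \xi(x,t)>b\}.$$
This is finite, because $P$ vanishes to infinite order at $t=0$ on the compact set $\bar\Omega_R$.

If $b<\xi<2Nb$, then $\xi^NE\leq(2Nb)^N\Lambda^2$. If $\xi=\xi(x,t)\geq2Nb$, apply \eqref{onestep} with $L=\xi/(Nb)$. By \eqref{balls}, the points $y$ occurring there satisfy
$$\xi(y,t/2)\geq2^\gamma(1-1/N)\,\xi>b.$$
Since $(1-1/N)^{-N}\leq4$, we get
$$\xi^NE(x,t)\leq4C_32^{-\gamma N}m+C_3\,\xi^Ne^{-\xi/(Nb)}\leq\frac m2+C_N.$$
It follows that $m$ is bounded by a constant depending only on $N,n,\alpha,\gamma,\Lambda$. Thus, for every large $N$,
\begin{equation}\label{decay}
E(x,t)\leq C_N\,\xi(x,t)^{-N}\qquad\text{when }\xi(x,t)>b.
\end{equation}

\smallskip
\noindent\emph{Step 3: pointwise bounds.} If $\xi(x,t)\leq2b$, the lemma follows from $P\leq\Lambda$. So let $\xi=\xi(x,t)>2b$. Then $\tilde B_t(x,2\sqrt t)\subset\Omega_R$. Shi's estimates give $|\nabla^j\Rm(g)|\leq Ct^{-1-j/2}$ for $j\leq2$ on $\tilde B_t(x,\sqrt t)\times[t/2,t]$. Let $Z$ be any of the tensors
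$$h(t),\qquad tS(t),\qquad\sqrt t\,\big(A(t)-A(t/2)\big).$$
On $\tilde B_t(x,\sqrt t)$, the connections of $g(s)$ and $\tilde g(s)$, $s\in[t/2,t]$, differ from that of $\tilde g(t)$ by at most $Ct^{-1/2}$. Hence $|Z|\leq C$ and $|\tilde\nabla Z|\leq Ct^{-1/2}$ there. For the third tensor, this uses that it is $\sqrt t$ times the time integral of terms of the form $g^{-1}*\nabla\Ric$ for the two flows.

By \eqref{decay} at times $t$ and $t/2$, the mean of $|Z|^2$ over $\tilde B_t(x,C^{-1}\sqrt t)$ is at most $C_N\xi^{-N}$. On the other hand, $|Z|\geq|Z(x)|/2$ on a concentric ball of radius $C^{-1}|Z(x)|\sqrt t$. Volume comparison therefore gives
\begin{equation}\label{point}
|Z(x)|\leq C_N\,\xi^{-N/(n+2)}.
\end{equation}
For $N\geq n+2$ this is the required bound for $h$ and $tS$.

To bound $A$, apply \eqref{point} at the times $2^{-j}t$, where $\xi$ is replaced by $2^{j\gamma}\xi$. Converting the norm $\sqrt s\,|\cdot|_{\tilde g(s)}$ from $s=2^{-j}t$ to $s=t$ costs a factor of at most $C_4^j$, with $C_4=C_4(n,\alpha)$. Since $A(x,0)=0$, we obtain
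$$\sqrt t\,|A|_{\tilde g}(x,t)\leq C_N\sum_{j\geq0}C_4^j\,(2^{j\gamma}\xi)^{-N/(n+2)}.$$
Fix $N\geq n+2$ as in Step 2, and so large that $2^{\gamma N/(n+2)}\geq2C_4$. Then the right side is at most $C/\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\epsilon$ and $\Lambda$ be as in Lemma \ref{extend}, let $C_2$ be the corresponding constant of Lemma \ref{improve}, and put $L=4+4C_2$. The two lemmas together show that
$$P\leq\tfrac12\ \text{ on }\Omega_R\times(0,\tau]\quad\Longrightarrow\quad P\leq\tfrac12\ \text{ on }\Omega_{R-L\tau^\gamma}\times(0,\tau'],$$
where $\tau'=\min\{(1+\epsilon)\tau,T\}$.

Fix $R$. By smoothness, $P\leq1/2$ on $\Omega_R\times(0,\tau_0]$ for some $\tau_0>0$. Apply the implication at the times $\tau_j=(1+\epsilon)^j\tau_0$ until $T$ is reached. The total decrease of $R$ is at most
$$L\sum_{\tau_j<T}\tau_j^\gamma\leq\frac{LT^\gamma}{1-(1+\epsilon)^{-\gamma}},$$
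which depends neither on $R$ nor on $\tau_0$. Letting $R\to\infty$, we find that $P\leq1/2$ on all of $M\times(0,T]$. Lemma \ref{improve} now applies with $\tau=T$ and every $R$. Letting $R\to\infty$ once more gives $P\equiv0$, so $g(t)=\tilde g(t)$ on $[0,T]$.
\end{proof}

\end{document}
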